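\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Hyperbolic horseshoes and topological conjugacy]
{Hyperbolic horseshoes for diffeomorphisms topologically conjugate to codimension one Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37D25, 37D20, 37D30, 37C15}
\keywords{Hyperbolic periodic points, horseshoes, expansive diffeomorphisms, dominated splittings}

\begin{abstract}
A smooth diffeomorphism that is topologically conjugate to an Anosov map may have zero Lyapunov exponents. On surfaces, Katok's theorem shows that it still has hyperbolic horseshoes. We prove that this remains true in every dimension for $C^\infty$ diffeomorphisms conjugate to a codimension one Anosov map, with no assumption on the regularity of the conjugacy and no dominated splitting. Moreover, every invariant measure is approximated in entropy by hyperbolic horseshoes, and hyperbolic periodic points are dense. In particular, this applies to all transitive expansive $C^\infty$ diffeomorphisms of closed orientable three-manifolds.

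The proof combines a reparametrization of unstable curves with a maximal rank argument that produces transverse homoclinic orbits.
\end{abstract}

\maketitle

\section{Introduction}

This paper builds on the horseshoe theorem of Katok \cite{K80} and on the reparametrization of smooth curves due to Yomdin \cite{Y} and Burguet \cite{B12,B24}. Let $f$ be a diffeomorphism of a closed connected manifold $M$ of dimension $d\ge2$. We list the Lyapunov exponents of an ergodic invariant probability measure $\nu$, with multiplicity, as
\[
\lambda_1(\nu)\ge\lambda_2(\nu)\ge\dots\ge\lambda_d(\nu).
\]
The measure is \emph{hyperbolic} if none of them is zero, and a periodic point is hyperbolic if the measure on its orbit is. By a \emph{horseshoe} we mean an infinite compact invariant set on which $f$ is topologically conjugate to an irreducible subshift of finite type. A \emph{hyperbolic horseshoe} is a horseshoe that is also a uniformly hyperbolic set. An Anosov diffeomorphism has \emph{codimension one} if its stable or its unstable bundle is one-dimensional.

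Katok \cite{K80} proved that a $C^{1+\alpha}$ surface diffeomorphism with positive entropy has hyperbolic horseshoes. In higher dimension his argument requires a hyperbolic measure, and positive entropy does not provide one. The product of an Anosov map and an irrational rotation has no periodic point, and Herman \cite{H} constructed a minimal diffeomorphism with positive entropy. It is natural to replace positive entropy by the strongest available topological hypothesis, and to ask:
\begin{quote}
\emph{If a smooth diffeomorphism is topologically conjugate to an Anosov diffeomorphism, must it have a hyperbolic periodic point?}
\end{quote}

Such a diffeomorphism can have non-hyperbolic periodic points, as in the examples of Katok \cite{K79} and Lewowicz \cite{L}. If the conjugacy is H\"older in both directions, then stable and unstable sets shrink exponentially and every periodic point is hyperbolic, although Gogolev \cite{Go} showed that the map need not be Anosov. Ures \cite{U} proved that an absolutely partially hyperbolic diffeomorphism of $\mathbb T^3$ homotopic to an Anosov map has a hyperbolic measure of maximal entropy. Castro, Oliveira and Pinheiro \cite{COP} studied maps conjugate to hyperbolic ones, taking hyperbolicity of the periodic points as a hypothesis. To our knowledge, without a H\"older conjugacy or an assumption on the derivative, the question was open in every dimension $d\ge3$. Our first result answers it in codimension one, and hence completely in dimension three.

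\begin{Main}\label{A}
Let $f$ be a $C^\infty$ diffeomorphism of a closed connected manifold that is topologically conjugate to a codimension one Anosov diffeomorphism. Then $f$ has a hyperbolic periodic point.
\end{Main}

Expansiveness and shadowing on an invariant set are not enough for this conclusion. The product of Smale's horseshoe with the germ $t\mapsto t-t^3$ has an isolated invariant set with both properties, and all measures on that set have a zero exponent. So the proof must use that the stable sets of $f$ are discs of the full dimension.

Our second concern is the amount of hyperbolicity that $f$ retains. A hyperbolic ergodic measure of positive entropy is approximated by hyperbolic horseshoes \cite{K80,Ge,ACW}. For the maps above, the same is true of all invariant measures, including those with zero exponents.

\begin{Main}\label{B}
Let $f$ be as in Theorem \ref{A}, and let $\mu$ be any $f$-invariant probability measure. For every $\varepsilon>0$ and every weak$^*$ neighborhood $\mathcal U$ of $\mu$, there is a hyperbolic horseshoe $\Lambda$ such that
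\[
\htop(f|_\Lambda)>h_\mu(f)-\varepsilon
\]
and all invariant probability measures on $\Lambda$ belong to $\mathcal U$. In particular, the hyperbolic periodic points of $f$ are dense in $M$, and
\[
\limsup_{n\to\infty}\frac1n\log\#\{x: f^nx=x,\ x\text{ is hyperbolic}\}=\htop(f).
\]
\end{Main}

Vieitez \cite{V} proved that an expansive $C^{1+\alpha}$ diffeomorphism of a closed connected orientable three-manifold, with no wandering points, is conjugate to a linear Anosov map of $\mathbb T^3$. Both theorems therefore hold for all such diffeomorphisms of class $C^\infty$. We do not treat higher codimension or finite smoothness, and we do not decide whether the measure of maximal entropy is itself hyperbolic.

The main difficulty is that the derivative is merely continuous in symbolic coordinates. Two orbits with the same itinerary for a long time need not be exponentially close, so the usual closing arguments lose control of the exponents. Suppose that the unstable leaves are one-dimensional. We first find horseshoes with a dominating expanded line bundle, and we let $c$ be the least number of zero exponents of an ergodic measure on such a horseshoe. Assuming $c\ge1$, we construct a horseshoe on which the zero exponents are separated from the negative ones by a dominated splitting. An entropy argument shows that asymptotic points of any such horseshoe converge exponentially fast. Finally, we add a transverse homoclinic orbit that violates this property.

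Both the dominated splitting and the homoclinic orbit require transversality. We obtain it by considering fields of subspaces along unstable curves that lie in a prescribed hyperplane at every point of a marked set. We take such a field of maximal rank, and we use the reparametrization lemma to pass to limits of its iterates.

Section 2 collects the facts that we need about horseshoes, cocycles and invariant manifolds. Section 3 contains the reparametrization lemma and the proofs of the two theorems.

\section{Preliminaries}

From now on $f$ is as in Theorem \ref{A}. We embed $M$ in a Euclidean space and write $d(\cdot,\cdot)$ for the distance of the induced Riemannian metric. All measures are probability measures.

\subsection{The linear model and horseshoes}

By the theorem of Franks \cite{F} and Newhouse \cite{N}, there are a hyperbolic automorphism $L$ of $\mathbb T^d$ and a homeomorphism $\pi:M\to\mathbb T^d$ with $\pi f=L\pi$. Let $\mathbb R^d=V^u\oplus V^s$ be the splitting of $L$. Our statements are unchanged if $f$ is replaced by $f^{-1}$, so we assume $\dim V^u=1$. Let $\beta>1$ be the modulus of the eigenvalue on $V^u$. Fix a norm on $\mathbb R^d$ for which $L|_{V^s}$ is a contraction, scaled so that balls of radius $10\beta$ embed in $\mathbb T^d$.

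For $x\in M$ and $v\in\mathbb R^d$, write $x+v=\pi^{-1}(\pi(x)+v)$. For a set $K\subset M$, put
\[
W^u(K)=K+V^u,\qquad W^u_\rho(K)=K+\{v\in V^u:|v|\le\rho\},
\]
and define $W^s(K)$ and $W^s_\rho(K)$ in the same way. On an unstable leaf $W^u(x)$, the terms \emph{leaf distance} and \emph{leaf length} refer to the norm on $V^u$. The map $f$ multiplies them by $\beta$. Unstable arcs become dense in $M$ as their leaf length tends to infinity.

We identify each horseshoe $Z$ with an irreducible one-step subshift of finite type. It has positive entropy and a local product structure. Periodic measures are dense among its invariant measures \cite{Si}. Every invariant measure on $Z$, or on $M$, is a limit of ergodic measures on the same set, in the weak$^*$ topology and in entropy \cite{EKW}. Applying a theorem of Anosov \cite{An} to $L$ gives the following.

\begin{Prop}\label{hull}
Let $K$ be an infinite, compact, totally disconnected, chain transitive invariant set. Every neighborhood of $K$ contains a horseshoe that contains $K$.
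\end{Prop}

Indeed, a fine partition of $K$ into open and closed sets identifies it with a subshift. For large $k$, the sequences whose words of length $k$ occur in $K$ form an irreducible subshift of finite type, and shadowing embeds this subshift near $K$.

Call a subset $E$ of an unstable leaf \emph{$(h,\kappa)$-rich} if, for every $n\ge0$, at least $\kappa e^{hn}$ unstable arcs of leaf length one are needed to cover $f^nE$.

\begin{Lem}\label{rich}
Let $Z$ be a horseshoe with entropy $h$. There is $C>1$ such that, for all $x\in Z$, $v\in V^s$ and $0<\rho\le1$, the set $(Z\cap W^u_\rho(x))+v$ is $(h,C^{-1}\rho^C)$-rich.
\end{Lem}

\begin{proof}
Translation preserves leaf distances, so we may take $v=0$. There is a constant $j_0$ with the following property. If $j=j_0+\lceil|\log\rho|/\log\beta\rceil$, then every point of $Z$ whose code agrees with that of $x$ on $(-\infty,j]$ lies in $W^u_\rho(x)$. For $n\ge j$, these codes have at least $\mathrm{const}\cdot e^{h(n-j)}$ different restrictions to $[j,n]$. Two points with different restrictions are a definite distance apart at some time in $[j,n]$. Their leaf distance at time $n$ is therefore bounded below, and the lemma follows.
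\end{proof}

\subsection{Linear cocycles and dominated splittings}\label{dom}

Let $A$ be a continuous invertible linear cocycle over a homeomorphism of a compact metric space. For an invariant measure $\nu$, put
\[
\lambda(A,\nu)=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\nu
=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\nu .
\]
This function of $\nu$ is affine and upper semicontinuous.

\begin{Prop}[\cite{Sc}]\label{uniform}
We have
\[
\lim_{n\to\infty}\frac1n\log\sup_x\|A^n(x)\|=\max\{\lambda(A,\nu):\nu\text{ ergodic}\}.
\]
\end{Prop}

A continuous invariant splitting $F\oplus E$ of $TM$ over a compact invariant set $K$ is \emph{dominated} if $\|D_xf^n|_E\|\,\|(D_xf^n|_F)^{-1}\|$ tends to zero exponentially, uniformly in $x\in K$. We always write the dominating bundle first. Let $s_1\ge\dots\ge s_d$ denote singular values.

\begin{Prop}[\cite{BG}]\label{gap}
The set $K$ has a dominated splitting $F\oplus E$ with $\dim F=i$ if and only if $s_{i+1}(D_xf^n)/s_i(D_xf^n)$ tends to zero exponentially, uniformly in $x\in K$.
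\end{Prop}

We also use the following standard consequences of the cone criterion.
\begin{enumerate}[(D1)]
\item The splitting extends to the maximal invariant set in a small neighborhood of $K$. Strict uniform exponential bounds on its bundles persist there.
\item The bundle $E$ has a unique invariant extension to $W^s(K)$ that is continuous on every $W^s_R(K)$. The bundle $F$ extends to $W^u(K)$ in the same way.
\item Let $y\in W^u(K)\cap W^s(K)$, and suppose that $F(y)\cap E(y)=\{0\}$. Then $F\oplus E$ is dominated on the union of $K$ and the orbit of $y$.
\end{enumerate}

\subsection{Invariant manifolds and entropy}\label{manifolds}

A local Pesin unstable manifold of an ergodic measure is a $C^\infty$ disc, whose dimension is the number of positive exponents \cite{BP}. Its backward iterates shrink, so it lies in an unstable arc. Hence
\begin{equation}\label{one}
\lambda_2(\nu)\le0\quad\text{for every ergodic measure }\nu.
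\end{equation}
If $h_\nu(f)>0$, Ruelle's inequality for $f$ and $f^{-1}$ gives $\lambda_1(\nu)>0>\lambda_d(\nu)$. In this case, by Ledrappier and Young \cite{LY}, the conditional measures of $\nu$ on Pesin stable manifolds are not Dirac masses. We need the following consequence.

\begin{Prop}\label{pair}
Let $\nu$ be ergodic with $h_\nu(f)>0$, and let $\lambda^-$ be its largest negative exponent. Every set of full measure contains points $x\ne y$ with
\[
\limsup_{n\to\infty}\frac1n\log d(f^nx,f^ny)\le\lambda^-.
\]
\end{Prop}

A \emph{$u$-horseshoe} is a horseshoe $Z$ with a dominated splitting $E^u\oplus E^{cs}$ in which $E^u$ is one-dimensional and uniformly expanded. By the strong unstable manifold theorem \cite{HPS}, each leaf $W^u(x)$ with $x\in Z$ is then a $C^\infty$ curve tangent to $E^u$. Backward iteration contracts the arcs $W^u_1(x)$ exponentially, so there are $C,\alpha>0$ with
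\begin{equation}\label{holder}
\text{Riemannian length of }W^u_\rho(x)\le C\rho^\alpha
\qquad(x\in Z,\ 0<\rho\le1).
\end{equation}
If $F\oplus E$ is any dominated splitting over $Z$, then the extension of $F$ is $C^\infty$ along each leaf of $W^u(Z)$. To see this, apply the same theorem to the map induced by $Df$ on the Grassmann bundle, whose fibers are contracted along the graph of $F$.

Given $\chi>0$, write
\[
x\sim y\quad\text{if}\quad\limsup_{n\to\infty}\frac1n\log d(f^nx,f^ny)<-\chi .
\]
This is an invariant equivalence relation. Proposition \ref{uniform} and the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH} give the usual description of local strong stable manifolds.

\begin{Prop}\label{strong}
Let $F\oplus E$ be a dominated splitting over $K$. Suppose that, for every ergodic measure on $K$, the exponents along $F$ are non-negative and those along $E$ are less than $-3\chi$. Then there are $\delta,C>0$ and $C^1$ discs $W^{ss}_{\mathrm{loc}}(x)$, $x\in K$, of dimension $\dim E$, with the following property. If $x\in K$, $y\in M$, $x\sim y$ and $d(f^nx,f^ny)\le\delta$ for all $n\ge0$, then $y\in W^{ss}_{\mathrm{loc}}(x)$ and
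\[
d(f^nx,f^ny)\le Ce^{-2\chi n}\qquad(n\ge0).
\]
In particular, $\sim$ is a closed relation on the pairs $(x,y)\in K\times M$ whose forward orbits stay $\delta$-close.
\end{Prop}

Finally, we recall Katok's theorem in arbitrary dimension.

\begin{Thm}[\cite{K80,Ge,ACW}]\label{katok}
Let $\nu$ be a hyperbolic ergodic measure of positive entropy for a $C^2$ diffeomorphism $g$ of a closed manifold. For every $\varepsilon>0$ and every neighborhood $\mathcal U$ of $\nu$, there is a hyperbolic horseshoe with entropy greater than $h_\nu(g)-\varepsilon$ whose invariant measures all belong to $\mathcal U$.
\end{Thm}

\section{Proof of the main results}

\subsection{Reparametrization of unstable arcs}\label{arcs}

Fix a horseshoe $Z$ with entropy $h$, a number $h'\in(0,h)$, and a finite list of bundles obtained from $TM$ by tensor and exterior products. We regard these bundles as subbundles of trivial Euclidean bundles. Let $B\ge2$ bound the norms of the maps induced by $Df^{\pm1}$ on them and on $TM$. Fix an integer $r\ge2$ with
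\begin{equation}\label{r}
\frac{2\log B}{r}<h'.
\end{equation}

An \emph{arc} $\gamma$ consists of an immersion $\sigma:[-1,1]\to M$ into an unstable leaf, together with at most two nowhere vanishing sections $w_1,w_2$ along $\sigma$ of bundles in the list. Put $w_0=\sigma'$. We require each $w_i$ to have a Lipschitz derivative of order $r-1$, and bounds on derivatives of order $r$ are understood almost everywhere. The sections $w_1,w_2$ matter only up to constant factors.

The \emph{center} of $\gamma$ is $\sigma(0)$, its \emph{core} is $\sigma([-\frac12,\frac12])$, and its \emph{size} is $|\sigma'(0)|$. A \emph{subarc} is obtained by composing with an injective affine map $\theta:[-1,1]\to[-1,1]$. The arc $f^n\gamma$ is obtained by applying $f^n$ to $\sigma$ and the induced linear maps to the sections. Given $\epsilon>0$, we call $\gamma$ \emph{tame} if its size is at most $\epsilon$ and
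\[
|w_i^{(s)}(t)|\le\tfrac1{10}|w_i(t)|\qquad(i\ge0,\ 1\le s\le r,\ |t|\le1).
\]
Then $e^{-|t|/10}\le|w_i(t)|/|w_i(0)|\le e^{|t|/10}$. Subarcs of tame arcs are tame, and so are all sufficiently short subarcs of any arc.

The next lemma is a version, for arcs carrying sections, of the reparametrization lemmas in \cite{Y,B12,B24}. The idea of counting only the short pieces is taken from \cite{B24}.

\begin{Lem}\label{step}
There is $N\ge1$ such that the following holds for all small $\epsilon>0$. If $\gamma$ is tame, then $[-\frac12,\frac12]$ can be divided into finitely many intervals $\theta([-\frac12,\frac12])$, with $\theta$ affine and $|\theta'|\le1/100$, so that every arc $f^N\gamma\circ\theta$ is tame and at most $e^{h'N}$ of these arcs have size less than $\epsilon/4$.
\end{Lem}

\begin{proof}
The sections of $f^N\gamma$, including its tangent vector, have the form $u_i=(G_i\circ\sigma)w_i$. Here $G_i$ is a smooth matrix function with $\|G_i\|\le B^N$ on $M$. If $\epsilon$ is small in terms of $N$, the derivatives of $G_i\circ\sigma$ of orders $1,\dots,r$ have norm at most one. After multiplying each $u_i$ by a constant, we therefore have
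\[
|u_i|\ge1,\qquad |u_i^{(s)}|\le R:=2^{r+1}B^{2N}\qquad(0\le s\le r).
\]
For an interval $I$, let $2I$ be the concentric interval of twice the length. Call $I$ \emph{good} if
\[
|I|^s|u_i^{(s)}|\le\tfrac1{10}|u_i|\quad\text{on }2I,\qquad i\ge0,\ 1\le s\le r.
\]
Every $I\subset[-\frac12,\frac12]$ with $|I|\le1/(10R)$ is good.

Divide $[-\frac12,\frac12]$ into $\lceil100R^{1/r}\rceil$ equal intervals $J$. Let $P_i$ be the Taylor polynomial of $u_i$ of degree $r-1$ at the center of $J$. On $2J$ we have
\[
|J|^s|u_i^{(s)}-P_i^{(s)}|\le R|J|^r\le\tfrac1{100}\qquad(0\le s\le r).
\]
Let $\mathcal R$ be the set of complex roots of those coordinates of the $P_i$ that do not vanish identically. Its cardinality is bounded independently of $N$. Factoring the coordinates gives
\[
|P_i^{(s)}(t)|\le\Big(\frac r{\operatorname{dist}(t,\mathcal R)}\Big)^s|P_i(t)|.
\]
Thus $I\subset J$ is good whenever $\operatorname{dist}(2I,\mathcal R)\ge20r|I|$.

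Bisect $J$ repeatedly, stopping at good intervals. At each stage the number of intervals that are not good is bounded independently of $N$, and there are at most $1+\log_2(10R)$ stages. In total we obtain at most $CR^{1/r}\log R$ good intervals, with $C$ independent of $N$. By \eqref{r}, this is at most $e^{h'N}$ for large $N$.

The subarcs of $f^N\gamma$ over the doubled good intervals satisfy the required derivative bounds. If one has size $b>\epsilon$, divide its interval into $\lceil2b/\epsilon\rceil$ equal parts. These parts are good, and the corresponding arcs have sizes between $\epsilon/4$ and $\epsilon$.
\end{proof}

Fix such $N$ and $\epsilon$, with $\epsilon$ so small that tame arcs have leaf length at most one. A tame arc is \emph{standard} if its size is at least $\epsilon/10$. A tame arc satisfies $|\sigma(t)-\sigma(0)|\ge|t|\,|\sigma'(0)|/2$. Hence there is $\rho_0>0$ such that the core of any standard arc with center $x$ contains $W^u_{\rho_0}(x)$. With the normalization $|w_1(0)|=|w_2(0)|=1$, the standard arcs with sections in given bundles form a compact set, for uniform convergence of $\sigma$ and of all the $w_i$.

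\begin{Lem}\label{successor}
There is $C>0$ with the following property. Let $\gamma$ be tame, and suppose that its core contains an $(h,\kappa)$-rich set $E$, with $\kappa\le1$. Then for some $n$ with $1\le n\le C(1+|\log\kappa|)$ there are at least $2e^{h'n}$ standard arcs $f^n\gamma\circ\theta$, with $|\theta'|\le1/200$, which are centered in $f^nE$ and are at mutual leaf distance at least one.
\end{Lem}

\begin{proof}
Iterating Lemma \ref{step} gives a tree of tame arcs. The cores in generation $j$ have disjoint interiors and cover the image under $f^{Nj}$ of the core of $\gamma$. Keep only those arcs whose core meets $f^{Nj}E$. Call an arc \emph{large} if its size is at least $\epsilon/4$, and let $L_j$ be the number of large arcs kept in generation $j$. Group the arcs of generation $j$ by their last large ancestor in generations $1,\dots,j$, if they have one. This gives
\[
\kappa e^{hNj}\le e^{h'Nj}+\sum_{i=1}^jL_ie^{h'N(j-i)}.
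\]
Put $q=\lceil3/\rho_0\rceil+1$. If $L_i<2qe^{h'Ni}$ for all $i\le j$, then $\kappa e^{(h-h')Nj}\le1+2qj$. This bounds $j$ by a constant multiple of $1+|\log\kappa|$. So $L_i\ge2qe^{h'Ni}$ for some $i$ satisfying a bound of the same form.

Let $n=Ni$. Order these large arcs along the leaf and retain every $q$th one. The retained cores are at leaf distance at least three, so the arcs are at leaf distance at least one. In each of them, take the subarc of half the parameter length that is centered at a point of $f^nE$ in the core. This subarc is standard.
\end{proof}

\begin{Lem}\label{limit}
Let $x\in Z$, $v\in V^s$ and $\eta>0$, and let $\gamma$ be an arc with $x+v$ in its interior. There are $n_j\to\infty$, points $x_j\in Z\cap W^u_\eta(x)$, and standard subarcs $\gamma_j$ of $f^{n_j}\gamma$ with centers $f^{n_j}(x_j+v)$, such that $\gamma_j$ converges to a standard arc centered in $Z$.
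\end{Lem}

\begin{proof}
Apply Lemmas \ref{rich} and \ref{successor} to shorter and shorter tame subarcs centered at $x+v$. The resulting times tend to infinity, because standard arcs have size at least $\epsilon/10$. The centers therefore approach $Z$. Now pass to a convergent subsequence.
\end{proof}

We next turn families of arcs into horseshoes. Let $\cC$ be a nonempty family of standard arcs centered in $Z$, and let $T,b>0$. Suppose that for each $\gamma\in\cC$ we have chosen an integer $n(\gamma)\in[1,T]$ and at least $e^{bn(\gamma)}$ subarcs of $f^{n(\gamma)}\gamma$ that belong to $\cC$ and are at mutual leaf distance at least one. We call them the \emph{successors} of $\gamma$.

Fix $\gamma_0\in\cC$. For an infinite chain of successors $\gamma_0,\gamma_1,\dots$, put $t_j=n(\gamma_0)+\dots+n(\gamma_{j-1})$. The curves $f^{-t_j}\gamma_j$ are nested and shrink to a point of $Z$. Let $Q$ be the set of all these points. The \emph{limit set} $Y$ consists of the limits of sequences $f^{n_j}x_j$ with $x_j\in Q$ and $n_j\to\infty$. It is a compact invariant subset of $Z$.

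\begin{Lem}\label{chain}
Every neighborhood of $Y$ contains a horseshoe $X\subset Z$ with entropy at least $b$.
\end{Lem}

\begin{proof}
Stop each chain at the first $j$ with $t_j\ge n$. If successors are chosen uniformly at random, each stopped chain has probability at most $e^{-bn}$. So there are at least $e^{bn}$ stopped chains. Extend each of them and take the corresponding point of $Q$. Any two of these points have leaf distance at most one at time zero, and at least one at time $n+T$. At some intermediate time their leaf distance lies in $[1,\beta]$, and they are then a definite distance apart in $M$. Thus the codes of points of $Q$ have at least $\mathrm{const}\cdot e^{bn}$ different restrictions to $[0,n]$.

For each $k$ there is a time after which all words of length $k$ in these codes occur in $Y$. Hence the subshift of finite type defined by the words of length $k$ of $Y$ has entropy at least $b$, and so does one of its irreducible components. For large $k$, this component lies in the given neighborhood.
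\end{proof}

\subsection{Proof of Theorem \ref{A}}

The argument has three preparatory steps. Each time we use Section \ref{arcs}, we choose its constants anew for the horseshoe and the bundles at hand. Unless stated otherwise, we take $h'=h/2$.

\subsubsection{Horseshoes with an expanded line bundle}

\begin{Lem}\label{uhorse}
Let $Z$ be a horseshoe with entropy $h$, and let $0<h'<h$. Then $Z$ contains a $u$-horseshoe with entropy at least $h'$.
\end{Lem}

\begin{proof}
Let $\cC$ be the family of all standard arcs centered in $Z$, with no additional sections. The measure of maximal entropy of $Z$ has smooth Pesin unstable curves, so $\cC\ne\varnothing$ by Lemma \ref{limit}. Lemmas \ref{rich} and \ref{successor} provide successors with $b=h'$ and with bounded times $n(\gamma)\le T$. The sizes of two standard arcs differ by a factor of at most ten, while $|\theta'|\le1/200$. Therefore tangent vectors are expanded by a factor greater than two in passing to a successor.

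Follow the points of $Q$ together with their tangent lines to $\gamma_0$, and form the limit set $\widehat Y$ in the projective bundle. It is compact and invariant, and it projects onto $Y$. For $(y,\ell)\in\widehat Y$ we have
\[
s_1(D_yf^n)\ge\|D_yf^n|_\ell\|\ge C^{-1}2^{n/T}.
\]
By \eqref{one}, the cocycle on $TM/\ell$ has no positive exponent for any ergodic measure on $\widehat Y$. By Proposition \ref{uniform}, its norm is at most $C_\eta e^{\eta n}$ for every $\eta>0$. This norm is an upper bound for $s_2(D_yf^n)$. Proposition \ref{gap} now gives a dominated splitting $E^u\oplus E^{cs}$ over $Y$, with $E^u$ a uniformly expanded line bundle. The lemma follows from (D1) and Lemma \ref{chain}.
\end{proof}

Horseshoes exist because $L$ has them. So we can define
\[
c=\min\big\{\#\{i:\lambda_i(\nu)=0\}:\nu\text{ is ergodic and supported on a $u$-horseshoe}\big\}.
\]
A measure of positive entropy shows that $c\le d-2$. By \eqref{one}, every ergodic measure on a $u$-horseshoe satisfies
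\begin{equation}\label{spectrum}
\lambda_1(\nu)=\int\log a\,d\nu>0,\qquad\lambda_i(\nu)=0\quad(2\le i\le c+1),
\end{equation}
where $a(x)=\|D_xf|_{E^u}\|$. Choose a $u$-horseshoe $Z$ on which the minimum is attained. For ergodic measures on $Z$,
\[
\lambda_{c+2}(\nu)=\lambda(\wedge^{c+2}Df,\nu)-\int\log a\,d\nu .
\]
The right side is upper semicontinuous, and it is negative at some ergodic measure. Since periodic measures are dense, we conclude that
\begin{equation}\label{P}
Z\text{ contains a periodic orbit $P$ with exactly $c$ zero exponents.}
\end{equation}
It remains to prove that $c=0$. \emph{For the rest of this subsection, we assume that $c\ge1$.}

\subsubsection{Separation of the zero exponents from the negative ones}

\begin{Lem}\label{split}
There is a $u$-horseshoe $X\subset Z$ with a dominated splitting $E^{cu}\oplus E^s$ such that $\dim E^{cu}=c+1$.
\end{Lem}

\begin{proof}
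Let $\cV=\wedge^{c+1}TM$, and consider the cocycle $A=a^{-1}\wedge^{c+1}Df$ over $Z$. By \eqref{spectrum}, its largest exponent is zero for every ergodic measure. Hence, for every $\eta>0$,
\begin{equation}\label{subexp}
\|A^n(x)\|\le C_\eta e^{\eta n}\qquad(x\in Z,\ n\ge0).
\end{equation}
Over $P$ there is a dominated splitting $F\oplus E$ with $\dim F=c+1$. Extend $E$ to $W^s(P)$ by (D2), and put
\[
H(y)=E(y)\wedge\big(\wedge^cT_yM\big)\subset\cV_y .
\]
This is an invariant field of hyperplanes. Over $P$, all exponents of $A|_H$ are negative. So there is $\zeta>0$ such that, for every $R>0$,
\begin{equation}\label{H}
\|A^n|_{H(y)}\|\le C_Re^{-\zeta n}\qquad(y\in Z\cap W^s_R(P),\ n\ge0).
\end{equation}

\emph{Step 1: a field of maximal rank.}
Apply Section \ref{arcs} to $Z$ and all exterior powers of $\cV$. A field of $k$-dimensional subspaces of $\cV$ along an arc is represented by a decomposable section of $\wedge^k\cV$. Call the points of $Z\cap W^s(P)$ \emph{marked}. On an arc centered in $Z$, call a field $S$ \emph{null} if $S(y)\subset H(y)$ at every marked point $y$ in the interior of the arc. Let $k$ be the largest rank of a null field on any such arc. The zero field is null, and every such arc has marked interior points. Thus $0\le k<\dim\cV$.

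Let $\cC$ be the family of standard arcs centered in $Z$ that carry two fields $S\subset S'$, of ranks $k$ and $k+1$, with $S$ null. A null field of rank $k$ can be enlarged to a field $S'$ near the center of its arc, and nullity is preserved by iteration. So $\cC\ne\varnothing$ by Lemma \ref{limit}.

Suppose that $\gamma_j\in\cC$ converges to $\gamma$, and let $y$ be a marked interior point of $\gamma$. For large $j$, the interior of $\gamma_j$ contains a point $y_j=y+v_j$ with $v_j\in V^s$ and $v_j\to0$. By the local product structure, $y_j\in Z$ for large $j$. Hence $y_j$ is marked, and $H(y_j)\to H(y)$. It follows that the field $S$ of $\gamma$ is null. So $\cC$ is compact.

By the maximality of $k$, the field $S'$ is not null on the core of any $\gamma\in\cC$. Thus the interior of the core contains a marked point $y$ with $S'(y)\not\subset H(y)$. By the preceding paragraph, this property persists at nearby marked points of nearby arcs. Compactness gives $R,\vartheta>0$ such that we can always choose $y\in W^s_R(P)$ for which $S'(y)$ contains a unit vector at distance at least $\vartheta$ from $H(y)$.

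\emph{Step 2: successors that contract $S$ and $\cV/S'$.}
Fix $\gamma\in\cC$ and such a point $y=\sigma(t_y)$. We have $S(y)\subset H(y)$. Also, every unit vector of $\cV_y/S'(y)$ has a representative in $H(y)$ of norm at most $1+\vartheta^{-1}$. Write
\[
\Phi_n(z)=\max\big\{\|A^n|_{S(z)}\|,\ \|A^n|_{\cV_z/S'(z)}\|\big\}\qquad(z\in Z\cap\gamma),
\]
where the second norm is that of the induced map between quotients. By \eqref{H}, $\Phi_n(y)\le Ce^{-\zeta n}$. Here and below, the constants do not depend on $\gamma$ or $n$.

Put $\theta_n(t)=t_y+e^{-\Gamma n}t$, with $\Gamma$ a large constant. The derivatives of $f^{\pm n}$ up to order $r+1$ grow at most exponentially in $n$. So does the Lipschitz constant of $\Phi_n$ as a function of the parameter, since the normalizing factor in $A^n$ equals $|(f^n\circ\sigma)'|/|\sigma'|$. For $\Gamma$ large, the arc $f^n\gamma\circ\theta_n$ is therefore tame, it has size at least $e^{-C_1n}$, and
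\[
\Phi_n(z)\le(C+1)e^{-\zeta n}\qquad\text{for all }z\in Z\text{ on }\gamma\circ\theta_n .
\]
By \eqref{holder}, the core of this tame arc contains $W^u_\rho(f^ny)$ with $\rho\ge e^{-C_2n}$. Lemmas \ref{rich} and \ref{successor} then give $m\le C_3n$ and two standard subarcs of $f^{n+m}\gamma\circ\theta_n$ that are centered in $Z$ and are at leaf distance at least one. Both belong to $\cC$. Take $\eta=\zeta/(2C_3)$ in \eqref{subexp}, and then fix $n$ so large that
\begin{equation}\label{half}
\Phi_{n+m}(z)\le C_\eta(C+1)e^{-\zeta n/2}\le\tfrac12
\qquad\text{for all }z\in Z\text{ on }\gamma\circ\theta_n .
\end{equation}
We take these two arcs as the successors of $\gamma$, with $T=\lceil(1+C_3)n\rceil$ and $b=T^{-1}\log2$.

\emph{Step 3: domination on the limit set.}
Follow the points of $Q$ together with the subspaces $S\subset S'$, and form the limit set $\widehat Y$ in the bundle of such pairs. It is compact and invariant, and it projects onto $Y$. By \eqref{half}, the norms of $A^j$ on $S$ and on $\cV/S'$ are at most $Ce^{-bj}$ over $\widehat Y$.

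Take an ergodic measure on $\widehat Y$. The exponents of $A$ are those on $S$, $S'/S$ and $\cV/S'$ taken together, and the largest is zero. So the exponent on the line bundle $S'/S$ is zero, and all the others are at most $-b$. Apply Proposition \ref{uniform} to the dual of $S'/S$ and to $\wedge^2A$. For every $\eta>0$ we obtain, uniformly on $Y$,
\[
\|A^j\|\ge C_\eta^{-1}e^{-\eta j},\qquad\|\wedge^2A^j\|\le C_\eta e^{(\eta-b)j}.
\]
Consequently
\[
\frac{s_{c+2}(Df^j)}{s_{c+1}(Df^j)}=\frac{\|\wedge^2A^j\|}{\|A^j\|^2}\le C_\eta^3e^{(3\eta-b)j}.
\]
Taking $\eta<b/3$, Proposition \ref{gap} gives the required splitting over $Y$. We conclude by (D1) and Lemma \ref{chain}.
\end{proof}

By \eqref{spectrum}, for every ergodic measure on $X$ the smallest exponent along $E^{cu}$ is zero. By domination, there is $\chi>0$ such that all exponents along $E^s$ are less than $-3\chi$. Fix this $\chi$ and the associated relation $\sim$.

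Call a $u$-horseshoe \emph{split} if it has a dominated splitting $E^{cu}\oplus E^s$, with $\dim E^{cu}=c+1$, such that all exponents of its ergodic measures along $E^s$ are less than $-3\chi$. Thus $X$ is split. By \eqref{spectrum}, Proposition \ref{strong} applies to every split horseshoe.

\subsubsection{Asymptotic points of a split horseshoe}

The next proof uses two returns of different lengths to a periodic orbit. A similar device appears in Sacksteder type theorems in dimension one \cite{DKN}, and invariant sets without strong connections were studied in \cite{BC}.

\begin{Lem}\label{rigid}
Let $X'$ be a split horseshoe. If $x,y\in X'$ and $y\in W^s(x)$, then $x\sim y$.
\end{Lem}

\begin{proof}
Take $\delta$ from Proposition \ref{strong} for $X'$. Choose $j_0$ so that points whose codes agree on $[-j_0,j_0]$ are $\delta$-close. Suppose that $x\not\sim y$. After iterating, we may assume that their codes agree on $[-j_0,\infty)$.

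Fix a periodic orbit in $X'$, with period $\tau$ and repeating word $\mathsf a$. Change the codes of $x$ and $y$ outside a long finite interval, so that they repeat $\mathsf a$ at both ends and still agree on $[-j_0,\infty)$. By the closedness in Proposition \ref{strong}, the new points remain inequivalent if the interval is long enough. They lie in the stable leaf of the same point $p$ of the periodic orbit. So one of them, say $z$, satisfies $z\not\sim p$. Its code is not periodic and has the form
\[
\cdots\mathsf a\,\mathsf a\,\mathsf a\,\mathsf b\,\mathsf a\,\mathsf a\,\mathsf a\cdots
\]
for some finite word $\mathsf b$.

Let $X_n\subset X'$ consist of all bi-infinite concatenations of the blocks $\mathsf b\mathsf a^n$ and $\mathsf b\mathsf a^{n+1}$. The point $z$ is isolated in the closure of its orbit. Hence, for some $l$, the word $\mathsf a^l\mathsf b\mathsf a^l$ occurs only once in its code. For large $n$, the occurrences of this word in a sequence of $X_n$ determine the decomposition into blocks. In particular, $X_n$ carries an ergodic measure of positive entropy. The negative exponents of this measure are those along $E^s$. By Proposition \ref{pair}, there are distinct points $x_n,y_n\in X_n$ with $x_n\sim y_n$.

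These points are forward asymptotic, so their block decompositions agree from some time on. Consider the last place where they disagree. After exchanging the points if necessary, the common tail is preceded by $\mathsf b\mathsf a^n$ in $x_n$ and by $\mathsf b\mathsf a^{n+1}$ in $y_n$. Shift both sequences so that time zero comes just after the initial part $\mathsf b\mathsf a^{j_0}$ of this block of $x_n$. In $y_n$, time zero then comes just after $\mathsf b\mathsf a^{j_0+1}$. The two codes agree on $[-j_0,\infty)$, so Proposition \ref{strong} gives
\[
d(f^mx_n,f^my_n)\le Ce^{-2\chi m}\qquad(m\ge0),
\]
with $C$ independent of $n$.

As $n\to\infty$, the points $x_n$ converge to an iterate $z'$ of $z$, and $y_n\to f^\tau z'$. Thus $d(f^mz',f^{m+\tau}z')\le Ce^{-2\chi m}$ for all $m\ge0$. Summing this estimate over $m,m+\tau,m+2\tau,\dots$ gives $z\sim p$, a contradiction.
\end{proof}

\subsubsection{Proof of the theorem}

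We enlarge the split horseshoe $X$ to one that violates Lemma \ref{rigid}.

Fix $x_0\in X$, and take $\delta$ from Proposition \ref{strong}. The disc $W^{ss}_{\mathrm{loc}}(x_0)$ has dimension $d-1-c<\dim V^s$. By invariance of domain, there are arbitrarily small $v_0\in V^s$ with $x_0+v_0\notin W^{ss}_{\mathrm{loc}}(x_0)$. Choose $v_0$ so small that the forward orbits of $x$ and $x+v$ stay $\delta$-close whenever $x\in M$, $v\in V^s$ and $|v|\le2|v_0|$. By Proposition \ref{strong}, we have $x_0\not\sim x_0+v_0$, and there is $\eta\in(0,|v_0|)$ such that
\begin{equation}\label{displaced}
x\not\sim x+v\qquad\text{if }x\in X\cap W^u_\eta(x_0),\ v\in V^s,\ |v-v_0|<\eta .
\end{equation}
We now call a point \emph{marked} if it is a forward or backward iterate of one of these points $x+v$. Marked points lie in $W^s(X)$. If $y$ is marked, then so is $y+v$ for all small $v\in V^s$.

Extend $E^u$ and $E^{cu}$ to $W^u(X)$, and extend $E^{cs}$ and $E^s$ to $W^s(X)$. We claim that some marked point $y\in W^u(X)$ satisfies
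\begin{equation}\label{transverse}
E^u(y)\cap E^{cs}(y)=\{0\}\qquad\text{and}\qquad E^{cu}(y)\cap E^s(y)=\{0\}.
\end{equation}

To prove the claim, put $\cV=TM\otimes\wedge^{c+1}TM$. On $W^u(X)$ consider the line field $\ell=E^u\otimes\wedge^{c+1}E^{cu}$. By Section \ref{manifolds}, it is smooth along unstable leaves. For $y\in W^s(X)$, let $H(y)$ be the kernel of the natural map
\[
\cV_y\longrightarrow\big(T_yM/E^{cs}(y)\big)\otimes\wedge^{c+1}\big(T_yM/E^s(y)\big).
\]
Then $H$ is an invariant field of hyperplanes, continuous on each $W^s_R(X)$. Condition \eqref{transverse} says exactly that $\ell(y)\not\subset H(y)$. This holds at every point of $X$.

Apply Section \ref{arcs} to $X$ and all exterior powers of $\cV$. On an arc in $W^u(X)$, call a field of subspaces $S\subset\cV$ \emph{null} if $S(y)\subset H(y)$ at every marked interior point. Suppose that the claim is false. Then $\ell$ is null on every arc in $W^u(X)$.

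Choose an arc $\gamma$ in $W^u(X)$ with a null field of the largest possible rank $k$. Long unstable arcs become dense. So, after replacing $\gamma$ by an iterate, we may assume that its interior contains $x_0+v$ for some $v\in V^s$ with $|v-v_0|<\eta$. By Lemma \ref{limit}, there are standard subarcs $\gamma_j$ of iterates of $\gamma$, with marked centers $z_j\in W^s_1(X)$, that converge to a standard arc $\gamma_\infty$ with center $z\in X$. Their fields $S_j$ are null. Let $S_\infty$ be the limit field.

The field $S_\infty$ is null. Indeed, a marked interior point $y$ of $\gamma_\infty$ is a limit of interior points $y+v_j$ of $\gamma_j$, with $v_j\in V^s$ and $v_j\to0$. These points are marked for large $j$, and $H(y+v_j)\to H(y)$. Moreover, $S_j(z_j)\subset H(z_j)$ for every $j$, and so
\[
S_\infty(z)\subset H(z).
\]
Since $z\in X$, we have $\ell(z)\not\subset H(z)$. Hence $S_\infty\oplus\ell$ is a field of rank $k+1$ on a short subarc centered at $z$. It is null, because both summands are. This contradicts the choice of $k$ and proves the claim.

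After iterating, we may assume that the point in \eqref{transverse} is $y=x+v$, with $x$ and $v$ as in \eqref{displaced}. Let $K$ be the union of $X$ and the orbit of $y$. This set is compact, totally disconnected and chain transitive. By (D3), both $E^u\oplus E^{cs}$ and $E^{cu}\oplus E^s$ are dominated over $K$. All invariant measures on $K$ are supported on $X$. By Proposition \ref{uniform}, $E^u$ is uniformly expanded over $K$, and the uniform exponential growth rate of $Df|_{E^s}$ over $K$ is less than $-3\chi$.

By Proposition \ref{hull} and (D1), $K$ is contained in a split horseshoe $X'$. But $x,y\in X'$, $y\in W^s(x)$ and $x\not\sim y$, contrary to Lemma \ref{rigid}. Therefore $c=0$, and the orbit $P$ in \eqref{P} is hyperbolic. This proves Theorem \ref{A}, and it shows in addition that
\begin{equation}\label{conclusion}
\text{some $u$-horseshoe contains a hyperbolic periodic orbit.}
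\end{equation}

\subsection{Proof of Theorem \ref{B}}

We first join two $u$-horseshoes by a transverse orbit. The next lemma plays the role that the dynamical Sard lemma of Buzzi, Crovisier and Sarig \cite{BCS} plays on surfaces.

\begin{Lem}\label{join}
Any two $u$-horseshoes $Z_1,Z_2$ are contained in a common $u$-horseshoe.
\end{Lem}

\begin{proof}
Take a smooth arc in $W^u(Z_1)$ whose interior meets $W^s(Z_2)$, and apply Lemma \ref{limit} to $Z_2$. We obtain arcs in $W^u(Z_1)$, with centers $y_j\in W^s_1(Z_2)$, that converge in the $C^1$ topology to an unstable arc with center $z\in Z_2$. Their tangent lines $E^u(y_j)$ converge to $E^u(z)$, and $E^{cs}(y_j)\to E^{cs}(z)$ by (D2). Thus $E^u(y_j)\cap E^{cs}(y_j)=\{0\}$ for large $j$.

Exchanging the two horseshoes gives a transverse orbit in the other direction. The union of $Z_1$, $Z_2$ and these two orbits is compact, totally disconnected and chain transitive. By (D3) and Proposition \ref{uniform}, it has a dominated splitting $E^u\oplus E^{cs}$ with $E^u$ uniformly expanded. Now apply Proposition \ref{hull} and (D1).
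\end{proof}

Let $\mu$, $\varepsilon$ and $\mathcal U$ be as in the theorem, with $\mathcal U$ open, and put $h_0=\max\{0,h_\mu(f)-\varepsilon\}$. Replace $\mu$ by a nearby convex combination with the measure of maximal entropy, and approximate the result by ergodic measures. This gives an ergodic measure in $\mathcal U$ with entropy greater than $h_0$. Theorem \ref{katok}, applied to $L$, then yields a horseshoe of $f$ with entropy greater than $h_0$ whose invariant measures all lie in $\mathcal U$. By Lemma \ref{uhorse}, it contains a $u$-horseshoe $Z_1$ with entropy greater than $h_0$. Let $\mu_1$ be the measure of maximal entropy of $Z_1$.

By \eqref{conclusion} and Lemma \ref{join}, there is a $u$-horseshoe $Z_3$ that contains both $Z_1$ and a hyperbolic periodic orbit. Let $\mu_P$ be the measure on this orbit. The function
\[
\varphi(\nu)=\lambda(Df|_{E^{cs}},\nu)
\]
is affine and upper semicontinuous on the invariant measures of $Z_3$. By \eqref{one}, we have $\varphi(\mu_1)\le0$ and $\varphi(\mu_P)<0$. For small $t>0$, the measure $\nu=(1-t)\mu_1+t\mu_P$ therefore satisfies
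\[
\nu\in\mathcal U,\qquad h_\nu(f)>h_0,\qquad\varphi(\nu)<0.
\]
Approximating $\nu$ in the weak$^*$ topology and in entropy, we find an ergodic measure on $Z_3$ with the same three properties. Its exponent along $E^u$ is positive and its other exponents are negative, so it is hyperbolic. Theorem \ref{katok}, now applied to $f$, gives the required hyperbolic horseshoe $\Lambda$.

Finally, let $\mu$ be the measure of maximal entropy of $f$, which has full support. Given a nonempty open set, choose $\mathcal U$ so that all its measures charge this set. Then $\Lambda$ meets the set. The periodic points of $\Lambda$ are hyperbolic and dense in $\Lambda$, so hyperbolic periodic points are dense in $M$. The periodic points of $\Lambda$ have upper exponential growth rate $\htop(f|_\Lambda)>\htop(f)-\varepsilon$, while all periodic points of $f$ have growth rate $\htop(L)=\htop(f)$. Letting $\varepsilon\to0$ proves the last assertion of Theorem \ref{B}. \qed

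\end{document}
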